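\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\e}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title{Ground states of frustrated lattice crystals\\ with long-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The ground states of the Ising antiferromagnet on the triangular lattice are determined for every interaction that is a completely monotone function of the squared distance and vanishes at infinity, and in particular for all inverse powers. They are the six configurations made of alternating rows. The proof bounds the energy from below by a sum over triangles and $2\times2$ rhombi. The striped structure persists under a small strain, uniformly in the interaction. On the face-centered cubic lattice the ground states are shown to be the twelve chalcopyrite configurations.
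\end{abstract}

\section{Introduction}

In this paper we find the ground states of the Ising antiferromagnet on the triangular lattice $\Lambda$ when the spins interact at all distances. The formal energy of a configuration $\sigma:\Lambda\to\{-1,1\}$ is
\begin{equation}\label{formal}
\sum_{\{x,y\}\subset\Lambda}f(|x-y|)\,\sigma_x\sigma_y ,
\end{equation}
and the model cases are the Coulomb, dipolar and van der Waals potentials $f(r)=r^{-1},r^{-3},r^{-6}$. The same energy describes a crystal of charges $\pm1$, or a repulsive lattice gas at half filling.

On the square lattice the checkerboard makes all nearest neighbors opposite. On the triangular lattice every triangle contains two equal spins, and the nearest-neighbor model has exponentially many ground states \cite{Wannier}. The choice among them is left to the tail of $f$. Numerical studies indicate that inverse powers select the \emph{striped} configurations, in which rows of spins $1$ alternate with rows of spins $-1$ (see \cite{SKM,KDMS}). To our knowledge this has not been proved for any inverse power. Two natural approaches fail. The Fourier transform of the interaction is not minimal at the frequency of the stripes, so that the Luttinger--Tisza bound \cite{LT} is not attained. Truncation is misleading: for the dipolar potential cut after third neighbors, stripes are not optimal (Example~\ref{zigzag}).

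We prove that the six striped configurations are the only ground states whenever
$$
f(r)=\int_{(0,\infty)}e^{-\alpha r^2}\,d\nu(\alpha),\qquad \nu\ge0,\quad\nu\ne0
$$
(Theorem~\ref{main}). This class contains $r^{-s}$ for every $s>0$, the Yukawa potentials and the Gaussians.

We start from an idea of Braides, Scilla and Tribuzio \cite{BST}. They minimize an antiferromagnetic energy with a nonuniform bulk term by covering $\Z^2$ with $2\times2$ squares, and showing through a four-point inequality that the checkerboard is optimal in each of them. In our setting the $2\times2$ squares become rhombi, with three possible orientations. The interaction between different tiles can no longer be discarded, and the main work is to show that it is controlled by the tiles themselves. The argument is as follows.

$\bullet$ Stripes are optimal in two kinds of tiles at once: no elementary triangle has three equal spins, and every $2\times2$ rhombus is neutral. The second property characterizes them.

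$\bullet$ It suffices to treat $f(r)=e^{-\alpha r^2}$. For each $\alpha$ we look for $\beta,\delta>0$ such that, in terms of densities,
\begin{equation}\label{informal}
\text{energy}\ \ge\ \text{energy of stripes}+\beta\,(\text{monochromatic triangles})+\delta\,(\text{squared charge of rhombi}).
\end{equation}
The three densities are affine functions of the spin correlations, so \eqref{informal} follows from an inequality between functions of the frequency.

$\bullet$ For $\alpha\ge1$ a four-point identity expresses the second-neighbor interaction through the two tiles. The gain on the rhombi then pays for all longer bonds.

$\bullet$ For $\alpha\le1$ we use Poisson summation. Convexity reduces the whole range to $\alpha=1$, where we are left with an elementary inequality in two variables.

\smallskip
The remainder in \eqref{informal} makes the result stable. Stripes remain the only ground states in a small external field, and on all lattices in a neighborhood of the triangular one that does not depend on $f$ (Theorem~\ref{strain}). We also treat the face-centered cubic lattice, the classical frustrated lattice in dimension three (Theorem~\ref{fcc}). In that case the Fourier bound is attained, and the task is to locate the minimum of a theta function.

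\smallskip
The problem of distributing charges optimally on a given lattice goes back to Born \cite{Born}. The closest result to ours is due to B\'etermin and Kn\"upfer \cite{BK}, who study it for the same kind of potentials and for \emph{real} charges with prescribed mean square. On orthorhombic lattices their minimizer takes the values $\pm1$, and therefore solves the Ising problem too. On the triangular lattice it is given by a theorem of Baernstein \cite{Baernstein} and has charges in the ratio $2:-1:-1$, so that the Ising problem is left open. Reflection positivity \cite{FILS} applies to cubic lattices, but every mirror of the triangular lattice contains sites and cannot be combined with a spin flip. For interactions of finite range we refer to \cite{KK,Korshunov} and to the recent \cite{JH}. On the face-centered cubic lattice, the chalcopyrite structure was singled out for the Coulomb potential by numerical computations \cite{MWZ}. Wide stripes also arise, by a different mechanism, when a short-range attraction competes with a long-range repulsion (see \cite{GS,FG,Reggiani}).

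Besides \cite{BST}, we borrow some standard tools. Lower bounds by overlapping clusters are classical for finite-range models \cite{KK,HS}. The use of a positive definite remainder, and the reduction to Gaussians, belong to the linear programming method for universal optimality \cite{CK}. The alternation between a theta series and its Poisson transform is as in \cite{Montgomery}.

The question also has an experimental side. Electrons in triangular moir\'e superlattices form stripes at half filling \cite{Jin}, and \eqref{formal} with a screened Coulomb potential is the usual classical model for them. Our result shows that in this model the pattern does not depend on the screening length.

{\bf Outline of the paper.} Section~\ref{sec:notation} collects notation and some facts on theta functions, and Section~\ref{sec:setting} defines the energy. In Section~\ref{sec:triangular} we introduce the tiles, prove \eqref{informal} in the two ranges of $\alpha$ and deduce the main result. Strained lattices are the subject of Section~\ref{sec:strain}, and the face-centered cubic lattice of Section~\ref{sec:fcc}. Section~\ref{sec:further} contains examples and a conjecture.

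\section{Notation and preliminaries}\label{sec:notation}

Given a lattice $\Lambda\subset\R^d$, we set $\Lambda^*=\{Q\in\R^d: Q\cdot z\in2\pi\Z\text{ for all }z\in\Lambda\}$.

\subsection{States and spectral measures}

A \emph{state} is a translation-invariant probability measure $P$ on $\{-1,1\}^\Lambda$, with expectation $\E$. A periodic configuration is identified with the uniform measure on its translates. The correlation function of a state is even and positive definite. By Herglotz's theorem,
\begin{equation}\label{spectral}
\E[\sigma_0\sigma_z]=\int\cos(k\cdot z)\,d\mu(k),\qquad z\in\Lambda,
\end{equation}
for a unique symmetric probability measure $\mu$ on $\R^d/\Lambda^*$, the \emph{spectral measure} of $P$.

\subsection{Theta functions}

For $\alpha>0$ we define
\begin{equation}\label{poisson}
F_\alpha(k):=\sum_{z\in\Lambda}e^{-\alpha|z|^2}\cos(k\cdot z)
=\frac{(\pi/\alpha)^{d/2}}{|\R^d/\Lambda|}\sum_{Q\in\Lambda^*}e^{-|k+Q|^2/(4\alpha)}>0 .
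\end{equation}
The second equality is Poisson's formula. We will also use Jacobi's triple product: for $0<q<1$,
\begin{equation}\label{triple}
\vartheta_q(u):=\sum_{n\in\Z}q^{n^2}e^{inu}=\gamma(q)\prod_{j\ge1}(1+r_j\cos u),\qquad r_j=\frac{2q^{2j-1}}{1+q^{4j-2}},
\end{equation}
with $\gamma(q)>0$. Each $r_j$ lies in $(0,1)$ and is strictly increasing in $q$.

\subsection{Preliminaries on the triangular lattice}

In Sections~\ref{sec:triangular} and \ref{sec:strain}, $\Lambda$ is the lattice generated by
$$
a_1=\Bigl(\tfrac{\sqrt3}2,-\tfrac12\Bigr),\qquad a_2=\Bigl(-\tfrac{\sqrt3}2,-\tfrac12\Bigr),\qquad a_3=(0,1)=-a_1-a_2 .
$$
The letters $i,j,l$ denote a permutation of $1,2,3$ whenever they appear together. Let $N(n)=\#\{z\in\Lambda:|z|^2=n\}$. The nonzero values of $|z|^2$ up to $12$ are $1,3,4,7,9,12$, and $N(9)=6$. It is classical that $N(n)$ is six times the number of divisors of $n$ congruent to $1$ modulo $3$ minus six times the number of those congruent to $2$. In particular $N(n)\le6n$ for $n\ge1$.

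For $z\in\Lambda$ we denote by $z'$ the element of $\{0,a_1,a_2,a_3\}$ congruent to $z$ modulo $2\Lambda$.

\begin{definition}[striped configurations]
For $j=1,2,3$ let $\chi_j:\Lambda\to\{-1,1\}$ be the character with $\chi_j(a_j)=1$ and $\chi_j(a_i)=-1$ for $i\neq j$. The six configurations $\pm\chi_j$ are called \emph{striped}.
\end{definition}

We have $\chi_j(z)=\cos(M_j\cdot z)$, where $M_3=(2\pi/\sqrt3,0)$ and $M_1,M_2$ are obtained from $M_3$ by rotations of angle $\pm2\pi/3$. We also set $M_0=0$ and $\chi_0=1$. By symmetry $F_\alpha(M_j)$ has the same value for $j=1,2,3$, which we denote by $F_\alpha(M)$.

\section{Setting of the problem}\label{sec:setting}

\begin{definition}[admissible potentials]
A function $f:(0,\infty)\to(0,\infty)$ is \emph{admissible} if $f(r)=\int e^{-\alpha r^2}d\nu(\alpha)$ for a positive measure $\nu$ on $(0,\infty)$.
\end{definition}

By Bernstein's theorem this means that $f$ is a nonzero completely monotone function of $r^2$ vanishing at infinity. The \emph{energy per site} of a state $P$ is
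\begin{equation}\label{energy}
\En_f(P):=\frac12\int\Bigl(\sum_{z\ne0}e^{-\alpha|z|^2}\E[\sigma_0\sigma_z]\Bigr)d\nu(\alpha)
=\frac12\int\Bigl(\int F_\alpha\,d\mu-1\Bigr)d\nu(\alpha),
\end{equation}
and a \emph{ground state} is a minimizer of $\En_f$ among all states.

The integral is well defined in $(-\infty,+\infty]$. Indeed, the integrand is at least $-1$, and $\nu((0,1])<\infty$. For $\alpha\ge1$ it is $O(e^{-\alpha r_0^2})$, where $r_0$ is the minimal distance in $\Lambda$, and $f(r_0)<\infty$.

\begin{remark}[lattice sums]
If $f$ is summable on $\Lambda\setminus\{0\}$, then $\En_f(P)=\frac12\sum_{z\neq0}f(|z|)\E[\sigma_0\sigma_z]$ by Fubini's theorem. For a general $f$, consider a periodic configuration with zero mean. Then $\mu$ is supported on finitely many points $k\notin\Lambda^*$, at which $F_\alpha(k)$ is bounded for $\alpha\le1$ by \eqref{poisson}. By dominated convergence, $\En_f$ is finite and equals the limit as $\e\to0$ of the same lattice sum with the convergence factor $e^{-\e|z|^2}$.
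\end{remark}

\section{The triangular lattice: a striped structure}\label{sec:triangular}

\subsection{A localization argument: triangles and $2\times2$ rhombi}

We cover $\Lambda$ by the translates of the triangle $\{0,a_1,-a_2\}$ and of the three rhombi $\{0,a_j,a_l,a_j+a_l\}$.

On the triangle, the three products $\sigma_0\sigma_{a_1}$, $\sigma_0\sigma_{-a_2}$, $\sigma_{a_1}\sigma_{-a_2}$ multiply to $1$. Hence they equal $\chi_j(a_1),\chi_j(a_2),\chi_j(a_3)$ for exactly one $j\in\{0,1,2,3\}$. We let $\rho_j$ be the probability of this event, so that $\rho_0$ is the density of monochromatic triangles. For the rhombi we set
$$
S_i:=\sigma_0+\sigma_{a_j}+\sigma_{a_l}+\sigma_{a_j+a_l},\qquad D(P):=\frac1{16}\sum_{i=1}^3\E[S_i^2].
$$
Writing $\theta_i=k\cdot a_i$ and $c_i=\cos^2(\theta_i/2)$, we associate to the two tiles the functions
$$
t(k):=\frac{1+\cos\theta_1+\cos\theta_2+\cos\theta_3}4,\qquad g(k):=c_1c_2+c_2c_3+c_3c_1 .
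$$
Both vanish at $M_1,M_2,M_3$. We have $g\ge0$, while $t$ changes sign. From $|1+e^{i\theta_1}+e^{-i\theta_2}|^2=1+8t$ we get $t\ge-\frac18$. Expanding $4c_jc_l=(1+\cos\theta_j)(1+\cos\theta_l)$ and using $\theta_1+\theta_2+\theta_3=0$, we obtain the \emph{four-point identity}
\begin{equation}\label{fourpoint}
\cos(\theta_j-\theta_l)-\cos\theta_i=8c_jc_l-8t ,
\end{equation}
which compares the two diagonals of a rhombus.

\begin{lemma}\label{tiles}
Let $P$ be a state with spectral measure $\mu$.
\begin{enumerate}
\item[\rm(i)] If $L$ is a linear combination of $1,\cos\theta_1,\cos\theta_2,\cos\theta_3$, then $\int L\,d\mu=\sum_{j=0}^3\rho_jL(M_j)$. In particular $\int t\,d\mu=\rho_0\ge0$.
\item[\rm(ii)] We have $\int g\,d\mu=D(P)\ge\frac32|\E\sigma_0|$. Moreover $D(P)=0$ if and only if $P$ is supported on the striped configurations.
\item[\rm(iii)] For all $z\in\Lambda$ and $k\in\R^2$,
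\begin{equation}\label{longbonds}
|\cos(k\cdot z)-\cos(k\cdot z')|\le\frac{16}3\,(|z|^2+1)\,g(k).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{spectral} and translation invariance, $\int\cos\theta_i\,d\mu=\sum_{j=0}^3\rho_j\chi_j(a_i)$.

(ii) By \eqref{spectral}, $\E[S_i^2]=\int|1+e^{i\theta_j}|^2|1+e^{i\theta_l}|^2d\mu=16\int c_jc_l\,d\mu$. Since $S_i$ is an even integer, $\E[S_i^2]\ge2|\E S_i|=8|\E\sigma_0|$.

The function $g$ vanishes only if two of the $c_i$ do; that is, only at $M_1,M_2,M_3$ modulo $\Lambda^*$. Hence $D(P)=0$ gives $\E[\sigma_0\sigma_{2z}]=1$ for all $z$, and $\sigma$ is almost surely $2\Lambda$-periodic. A rhombus contains one site of each class modulo $2\Lambda$ and is almost surely neutral, so two classes carry each sign. The six such configurations are the striped ones. The converse is clear.

(iii) We have $1-c_i=\sin^2\frac{\theta_j+\theta_l}2\le(\sqrt{c_j}+\sqrt{c_l})^2\le2(c_j+c_l)$, whence
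$$
\sin^2\theta_i=4c_i(1-c_i)\le8g .
$$
Every $w\in\Lambda$ is a sum of at most $2|w|/\sqrt3$ of the vectors $\pm a_i$. Since $|\sin|$ is subadditive, $|\sin(k\cdot w)|\le\frac2{\sqrt3}|w|\sqrt{8g}$. We apply this to $w_\pm=(z\pm z')/2\in\Lambda$ and obtain
$$
|\cos(k\cdot z)-\cos(k\cdot z')|=2|\sin(k\cdot w_+)\sin(k\cdot w_-)|\le\frac{64}3|w_+||w_-|\,g .
$$
It remains to note that $|w_+||w_-|\le\frac12(|w_+|^2+|w_-|^2)\le\frac14(|z|^2+1)$.
\end{proof}

In view of Lemma~\ref{tiles}, inequality \eqref{informal} follows from a pointwise bound $F_\alpha\ge F_\alpha(M)+\beta t+\delta g$. We prove it in the next two subsections.

\subsection{Short-range Gaussians}

\begin{proposition}\label{short}
For $\alpha\ge1$ there exists $\beta\ge2e^{-\alpha}$ such that
$$
F_\alpha(k)\ge F_\alpha(M)+\beta\,t(k)+2e^{-3\alpha}g(k)\qquad\text{for all }k\in\R^2 .
$$
\end{proposition}

\begin{proof}
Set $q=e^{-\alpha}\le e^{-1}$.

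{\bf Step 1: the first four shells.} Let $X,Y,U,Z$ be one half of the sum of $\cos(k\cdot z)$ over $|z|^2=1,3,4,7$, respectively. Thus $X=\sum\cos\theta_i$, $Y=\sum_{j<l}\cos(\theta_j-\theta_l)$ and $U=\sum\cos2\theta_i$. The product formula for cosines gives
$$
2X^2=3+2X+2Y+U,\qquad 2XY=2X+2U+Z .
$$
Together with the definition of $t$ and \eqref{fourpoint}, this yields
\begin{equation}\label{shells}
\begin{aligned}
X&=-1+4t,& Y&=-1-20t+8g,\\
U&=3+16t-16g+32t^2,\quad& Z&=-2-8t+16g+64tg-224t^2 .
\end{aligned}
\end{equation}
The contribution of these shells to $F_\alpha(k)-F_\alpha(M)$ is therefore
$$
(8q-40q^3+32q^4-16q^7)\,t+\bigl(16q^3-32q^4+(32+128t)q^7\bigr)g+(64q^4-448q^7)\,t^2 .
$$
The coefficient of $t$ is at least $(8-40e^{-2}-16e^{-6})q\ge2q$. Since $t\ge-\frac18$, the coefficient of $g$ is at least $(16-32e^{-1})q^3\ge4q^3$. The last term is nonnegative because $e^3>7$.

{\bf Step 2: the tail.} In the terms with $|z|^2\ge9$ we replace $\cos(k\cdot z)$ by $\cos(k\cdot z')$. This does not change their values at the points $M_j$. By rotational symmetry, the new sum equals $b_0+b_1X$ with constants $b_0,b_1\ge0$. It contributes $4b_1t$ to $F_\alpha(k)-F_\alpha(M)$, and we add $4b_1$ to the coefficient of $t$.

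By \eqref{longbonds}, the error made in the replacement is at most $g$ times
$$
\frac{16}3\sum_{n\ge9}(n+1)N(n)q^n\le q^3\Bigl(320e^{-6}+32\sum_{n\ge12}n(n+1)e^{3-n}\Bigr).
$$
The first term of the last series is $156e^{-9}<0.0193$, and the ratio of consecutive terms is at most $7/(6e)<0.43$. The expression in parentheses is thus less than $0.80+1.09<2$. Combining this with Step 1 proves the claim.
\end{proof}

\subsection{Long-range Gaussians}

The dual lattice $\Lambda^*$ is triangular, and $M_3$ is the midpoint of one of its edges. We write
$$
p=\Bigl(\frac{2\xi}{\sqrt3},2\eta\Bigr),\qquad V_3:=\Bigl\{p:\ |\eta|\le\frac{\pi-|\xi|}3\Bigr\}.
$$
The vertices of the rhombus $M_3+V_3$ are the endpoints of that edge and the centers of the two adjacent triangles. If $V_1,V_2$ are the corresponding rotations of $V_3$, then the three sets $M_j+V_j$ cover $\R^2/\Lambda^*$. We define
$$
\Psi_j(p):=e^{-|p|^2/4}\Bigl(0.01+0.99\cosh\frac{p\cdot M_j}2\Bigr).
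$$

\begin{lemma}\label{elementary}
There exists $\delta_0>0$ such that $\Psi_j(p)\ge1+6\,t(M_j+p)+\delta_0|p|^2$ for all $p\in V_j$ and $j=1,2,3$.
\end{lemma}

\begin{proof}
By symmetry we take $j=3$. At $M_3+p$ we have $\theta_1=\pi+\xi-\eta$, $\theta_2=-\pi-\xi-\eta$ and $\theta_3=2\eta$. Hence
$$
t=\tfrac12\cos\eta\,(\cos\eta-\cos\xi),\qquad \Psi_3=B(\xi)e^{-\eta^2},\qquad B(\xi):=e^{-\xi^2/3}\Bigl(0.01+0.99\cosh\frac{2\pi\xi}3\Bigr).
$$
These functions are even in $\xi$ and in $\eta$, so we may suppose that $\xi,\eta\ge0$.

{\bf Step 1: a bound for $B$.} We claim that
\begin{equation}\label{Bbound}
B(\xi)\ge1+3.6\,(1-\cos\xi)\qquad\text{for }0\le\xi\le\pi .
\end{equation}
For $\xi\ge2$ we have $B(\xi)\ge0.495\,e^{(2\pi\xi-\xi^2)/3}\ge0.495\,e^{(4\pi-4)/3}>8.2$, which is enough.

For $s=\xi^2\le4$ we use $e^{s/3}\le1+\frac s3+\frac{s^2}{18}+\frac{s^3}{110}$. It suffices to check this at $s=4$, since the Taylor remainder divided by $s^3$ is increasing. It follows that
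$$
(1+1.8s)\,e^{s/3}\le1+2.14s+0.66s^2+0.11s^3+0.017s^4 .
$$
On the other hand, the power series of $\cosh$ gives
$$
0.01+0.99\cosh\frac{2\pi\xi}3\ge1+2.17s+0.79s^2+0.11s^3+0.009s^4 .
$$
As $0.13s^2\ge0.008s^4$ for $s\le4$, we get $B\ge1+1.8s$, and \eqref{Bbound} follows from $1-\cos\xi\le s/2$.

{\bf Step 2: a polynomial inequality.} Set $y=\cos\eta\in[\frac12,1]$ and $v=1-\cos\xi$. The constraint $\xi\le\pi-3\eta$ reads
\begin{equation}\label{constraint}
0\le v\le1+\cos3\eta=(1+y)(2y-1)^2 .
\end{equation}
We have $e^{-\eta^2}\ge y^2$, with strict inequality for $\eta>0$. By \eqref{Bbound},
\begin{equation}\label{Hbound}
\Psi_3-1-6t\ \ge\ H:=(1-y)(2y-1)+vy\,(3.6y-3),
\end{equation}
again with strict inequality for $\eta>0$.

If $y\ge\frac56$, both terms of $H$ are nonnegative. If $y\le\frac56$, then $y(1+y)\le\frac{55}{36}$, and \eqref{constraint} gives
$$
H\ge(2y-1)\Bigl(1-y-\frac{55}{36}(2y-1)(3-3.6y)\Bigr)=(2y-1)\Bigl(11y^2-\frac{47}3y+\frac{67}{12}\Bigr).
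$$
The last quadratic has discriminant $-\frac29$. Hence $H\ge0$ in all cases.

{\bf Step 3: conclusion.} For $y\ge0.9$ we have $H\ge0.8(1-y)+0.2v\ge c|p|^2$ for some $c>0$. For $y\le0.9$ the left-hand side of \eqref{Hbound} is continuous and strictly positive on a compact set. The existence of $\delta_0$ follows.
\end{proof}

\begin{proposition}\label{long}
There exists $\delta_1>0$ such that, for $0<\alpha\le1$,
$$
F_\alpha(k)\ge F_\alpha(M)\Bigl(1+\frac{6\,t(k)+\delta_1g(k)}\alpha\Bigr)\qquad\text{for all }k\in\R^2 .
$$
\end{proposition}

\begin{proof}
We may write $k=M_j+p$ with $p\in V_j$. The coset $M_j+\Lambda^*$ is symmetric about the origin, so that \eqref{poisson} gives
\begin{equation}\label{ratio}
\frac{F_\alpha(M_j+p)}{F_\alpha(M_j)}=e^{-|p|^2/(4\alpha)}\sum_{Q\in M_j+\Lambda^*}\omega(Q)\cosh\frac{p\cdot Q}{2\alpha},
\end{equation}
where $\omega$ is the probability proportional to $e^{-|Q|^2/(4\alpha)}$.

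The points of the coset satisfy $|Q|^2=\frac{4\pi^2}3n$ with $n=1$ or $n\ge3$. There are at most $N(n)/3\le2n$ of them for each $n$, and for $n=1$ they are $\pm M_j$. The weight of all the others, relative to that of $\pm M_j$, is at most
\begin{equation}\label{weight}
\sum_{n\ge3}n\,e^{-(n-1)\pi^2/3}<0.005 .
\end{equation}
Hence $\pm M_j$ carry weight more than $0.99$. Since $\cosh\ge1$, the ratio \eqref{ratio} is at least
$$
0.01\,e^{w_0/\alpha}+0.495\,e^{w_+/\alpha}+0.495\,e^{w_-/\alpha},\qquad w_0=-\frac{|p|^2}4,\quad w_\pm=w_0\pm\frac{p\cdot M_j}2 .
$$
As $1/\alpha\ge1$, Bernoulli's inequality gives $e^{w/\alpha}\ge1+(e^w-1)/\alpha$ for every real $w$. Therefore
\begin{equation}\label{bernoulli}
\frac{F_\alpha(M_j+p)}{F_\alpha(M_j)}\ge1+\frac{\Psi_j(p)-1}\alpha .
\end{equation}
Finally $g(M_j+p)\le C|p|^2$, because $g$ is smooth, periodic, nonnegative and zero at $M_j$. We conclude by Lemma~\ref{elementary}, with $\delta_1=\delta_0/C$.
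\end{proof}

\subsection{The structure result}

\begin{theorem}\label{main}
Let $f$ be admissible. Then there exists $c_f>0$ such that every state $P$ on the triangular lattice satisfies
\begin{equation}\label{peierls}
\En_f(P)\ge\En_f(\chi_1)+c_f\,D(P).
\end{equation}
The ground states are exactly the states supported on the six striped configurations. In particular, these are the only periodic configurations of minimal energy. The same holds for the energy $\En_f(P)-h\,\E\sigma_0$ whenever $|h|<\frac32c_f$.
\end{theorem}

\begin{proof}
Set $\delta(\alpha)=2e^{-3\alpha}$ for $\alpha\ge1$ and $\delta(\alpha)=\delta_1F_\alpha(M)/\alpha$ for $\alpha<1$. This function is positive, and it is bounded on $(0,1)$ by \eqref{poisson}. We integrate the inequalities of Propositions~\ref{short} and \ref{long} with respect to $\mu$. In both the coefficient of $t$ is positive, so that Lemma~\ref{tiles}(i),(ii) gives
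$$
\int F_\alpha\,d\mu\ge F_\alpha(M)+\delta(\alpha)D(P).
$$
Integrating in $\nu$ we obtain \eqref{peierls} with $c_f=\frac12\int\delta\,d\nu\in(0,\infty)$. All states supported on the striped configurations have energy $\En_f(\chi_1)$ and zero magnetization. The remaining claims then follow from Lemma~\ref{tiles}(ii).
\end{proof}

\begin{remark}[arbitrary configurations]
Let $f$ be summable and let $\sigma$ be any configuration. Restrict $\sigma$ to an $L\times L$ rhombus and extend it periodically. The energy per period differs by $o(L^2)$ from the sum \eqref{formal} over the pairs in the rhombus. Hence the lower limit of that sum divided by $L^2$ is at least $\En_f(\chi_1)$, with no assumption on $\sigma$.
\end{remark}

\section{Strained lattices}\label{sec:strain}

Let $A$ be a linear map such that
\begin{equation}\label{close}
(1-\e)|x|^2\le|Ax|^2\le(1+\e)|x|^2\qquad\text{for all }x\in\R^2 .
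\end{equation}
We identify the configurations on $A\Lambda$ with those on $\Lambda$. The energy is then given by \eqref{energy}, with $F_\alpha$ replaced by
$$
F^A_\alpha(k):=\sum_{z\in\Lambda}e^{-\alpha|Az|^2}\cos(k\cdot z).
$$
We first compare the three orientations of the stripes.

\begin{lemma}\label{orientation}
Suppose that $Aa_i\cdot Aa_j<0$ for $i\ne j$. Then, for every $\alpha>0$, the difference $F^A_\alpha(M_1)-F^A_\alpha(M_3)$ has the same sign as $|Aa_3|-|Aa_1|$, and likewise for the other pairs of indices.
\end{lemma}

\begin{proof}
Set $p_i=-Aa_j\cdot Aa_l>0$, so that $|Aa_3|^2-|Aa_1|^2=p_1-p_3$. To $z=ma_1+na_2$ we associate $(n_1,n_2,n_3)=(-n,m,n-m)$. This is a bijection onto the integer triples with zero sum, and
$$
|Az|^2=\sum_ip_in_i^2,\qquad\chi_j(z)=(-1)^{n_j}.
$$
Let $\vartheta_i$ be the function \eqref{triple} with $q=e^{-\alpha p_i}$, and let $\tilde\vartheta_i(u)=\vartheta_i(u+\pi)$. Then $2\pi F^A_\alpha(M_j)=\int_{-\pi}^\pi\tilde\vartheta_j\vartheta_i\vartheta_l\,du$. Pairing $u$ with $u+\pi$ we get
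$$
2\pi\bigl(F^A_\alpha(M_1)-F^A_\alpha(M_3)\bigr)=\int_{-\pi/2}^{\pi/2}(\vartheta_2-\tilde\vartheta_2)(\tilde\vartheta_1\vartheta_3-\vartheta_1\tilde\vartheta_3)\,du .
$$
By \eqref{triple}, for $|u|<\pi/2$ the ratio $\vartheta_q(u)/\vartheta_q(u+\pi)$ is larger than $1$ and strictly increasing in $q$. The integrand therefore has the sign of $p_1-p_3$.
\end{proof}

\begin{theorem}\label{strain}
There exists $\e>0$ with the following property. If $A$ satisfies \eqref{close} and $f$ is admissible, then the ground states on $A\Lambda$ are exactly the states supported on those configurations $\pm\chi_j$ for which $|Aa_j|$ is largest.
\end{theorem}

\begin{proof}
Let $m_\alpha=\min_{j=1,2,3}F^A_\alpha(M_j)$. We show that, if $\e$ is small enough, then
\begin{equation}\label{goal}
\int F^A_\alpha\,d\mu\ge m_\alpha+\delta(\alpha)D(P)
\end{equation}
for all states and all $\alpha>0$, with $\delta$ positive and piecewise continuous. By Lemma~\ref{orientation}, the minimum $m_\alpha$ is attained, for every $\alpha$, exactly at the indices $j$ in the statement. Integration in $\nu$ and Lemma~\ref{tiles}(ii) then prove the theorem.

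Given an even summable function $G$ on $\Lambda$, we will use the decomposition
$$
\widehat G(k):=\sum_zG(z)\cos(k\cdot z)=\sum_zG(z)\cos(k\cdot z')+R_G(k).
$$
The remainder $R_G$ vanishes at $M_0,\dots,M_3$. By Lemma~\ref{tiles}(i),
\begin{equation}\label{split}
\int\widehat G\,d\mu=\sum_{j=0}^3\rho_j\,\widehat G(M_j)+\int R_G\,d\mu .
\end{equation}

{\bf Step 1: large $\alpha$.} Let $\e\le0.1$, $\alpha\ge1$ and $G(z)=e^{-\alpha|Az|^2}$. Considering the vectors $\pm a_1,\pm a_2$ we see that $\widehat G(M_0)-\widehat G(M_3)\ge8e^{-1.1\alpha}$. The sum in \eqref{split} is thus at least $m_\alpha+8e^{-1.1\alpha}\rho_0$.

The terms of $R_G$ with $|z|\le1$ vanish. By \eqref{fourpoint}, those with $|z|^2=3$ add up to $16\sum_iG(a_j-a_l)(c_jc_l-t)$. We estimate the others by \eqref{longbonds}. With an absolute constant $C$, this gives
$$
\int F^A_\alpha\,d\mu\ge m_\alpha+(8e^{-1.1\alpha}-48e^{-2.7\alpha})\rho_0+(16e^{-3.3\alpha}-Ce^{-3.6\alpha})D(P).
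$$
Hence \eqref{goal} holds for $\alpha\ge\alpha_1$, where $\alpha_1\ge1$ is an absolute constant.

{\bf Step 2: $1\le\alpha\le\alpha_1$.} Let $G(z)=e^{-\alpha|Az|^2}-e^{-\alpha|z|^2}$. Then $\sum_z(1+|z|^2)|G(z)|\le\kappa$, where $\kappa\to0$ as $\e\to0$ uniformly in this range of $\alpha$. We have
$$
F_\alpha(M)+\widehat G(M_j)\ge m_\alpha\quad(j=1,2,3),\qquad F_\alpha(M)+\widehat G(M_0)\ge m_\alpha-2\kappa .
$$
We write $F^A_\alpha=F_\alpha+\widehat G$, and apply Proposition~\ref{short} to the first term and \eqref{split}, \eqref{longbonds} to the second. This gives
$$
\int F^A_\alpha\,d\mu\ge m_\alpha+(2e^{-\alpha}-2\kappa)\rho_0+\Bigl(2e^{-3\alpha}-\frac{16}3\kappa\Bigr)D(P),
$$
and \eqref{goal} follows for small $\e$.

{\bf Step 3: $\alpha\le1$.} Poisson's formula for $F^A_\alpha$ is \eqref{poisson}, up to a constant factor, with the scalar product of the frequencies replaced by $A^{-T}p\cdot A^{-T}Q$. The left-hand side of \eqref{weight} becomes
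$$
\sum_{n\ge3}n\exp\Bigl(-\frac{\pi^2}3\Bigl(\frac n{1+\e}-\frac1{1-\e}\Bigr)\Bigr),
$$
which is less than $0.01$ for small $\e$. So \eqref{bernoulli} holds for $F^A_\alpha$, with the function $\Psi^A_j$ defined by the new scalar product.

The difference $\Psi^A_j-\Psi_j$ is even, vanishes at $0$, and tends to $0$ in $C^2(V_j)$ as $\e\to0$. It is therefore bounded by $\frac12\delta_0|p|^2$ for small $\e$. Arguing as in Proposition~\ref{long}, we obtain
$$
F^A_\alpha\ge F^A_\alpha(M_j)\Bigl(1+\frac{6t+\frac12\delta_1g}\alpha\Bigr)\qquad\text{on }M_j+V_j .
$$
We may replace $F^A_\alpha(M_j)$ by $m_\alpha$: this is clear where the parenthesis is nonnegative, and elsewhere it follows from $F^A_\alpha>0$. The resulting inequality holds for all $k$, and its integral gives \eqref{goal}.
\end{proof}

\section{The face-centered cubic lattice}\label{sec:fcc}

In this section $\Lambda=\{z\in\Z^3:z_1+z_2+z_3\in2\Z\}$, and indices are taken modulo $3$. The \emph{chalcopyrite configurations} are the twelve functions
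\begin{equation}\label{chalco}
\sigma_z=(-1)^{z_{i+1}}\Bigl(\pm\cos\frac{\pi z_i}2\pm\sin\frac{\pi z_i}2\Bigr),\qquad i=1,2,3,
\end{equation}
with independent signs. Each of them is a checkerboard on every plane $z_i=\text{const}$, and changes sign under the translation by two units in the $i$-th direction.

\begin{lemma}\label{Wpoints}
For every $\alpha>0$, the minimum points of $F_\alpha$ are exactly those $k$ for which $(\cos k_1,\cos k_2,\cos k_3)$ is a permutation of $(1,-1,0)$.
\end{lemma}

\begin{proof}
With $q=e^{-\alpha}$ we have $2F_\alpha(k)=\prod_i\vartheta_q(k_i)+\prod_i\vartheta_q(k_i+\pi)$. For $s\in[-1,1]$ set
$$
w(s)=\sum_j\operatorname{artanh}(r_js),\qquad m(s)=\frac12\sum_j\log(1-r_j^2s^2).
$$
Writing $s_i=\cos k_i$, formula \eqref{triple} gives
$$
F_\alpha(k)=\gamma(q)^3\,e^{m(s_1)+m(s_2)+m(s_3)}\cosh\bigl(w(s_1)+w(s_2)+w(s_3)\bigr).
$$
The function $w$ is odd and strictly increasing. We claim that $m$ is a strictly concave function of $w$. Indeed, with $v_j=(1-r_j^2s^2)^{-1}$,
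$$
\frac{dm}{dw}=-s\,\frac{\sum_jr_j^2v_j}{\sum_jr_jv_j}.
$$
The fraction is the mean of $r_j$ with weights $r_jv_j$. Its derivative with respect to $s^2$ is the covariance of $r_j$ and $r_j^2v_j$ for these weights. This is nonnegative, since $r_j^2v_j$ increases with $r_j$. Hence $dm/dw$ is strictly decreasing.

If two of the $s_i$ lie in $(-1,1)$, we can vary them keeping the sum of their values of $w$ fixed. By strict concavity this lowers $F_\alpha$ in at least one direction. At a minimum point we may thus suppose that $|s_1|=|s_2|=1$. We write $s=s_3$ and omit the constant factor $\gamma(q)^3e^{2m(1)}$.

If $s_1=-s_2$, what remains is
$$
e^{m(s)}\cosh w(s)=\frac12\Bigl(\prod_j(1+r_js)+\prod_j(1-r_js)\Bigr)\ge1,
$$
with equality only for $s=0$. If $s_1=s_2$, what remains is at least $e^{m(s)}\cosh w(1)$. This is larger than $1$ for $s=0$, and at least $e^{m(s)}\cosh w(s)>1$ for $s\ne0$.
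\end{proof}

\begin{theorem}\label{fcc}
For every admissible $f$, the ground states on the face-centered cubic lattice are exactly the states supported on the twelve chalcopyrite configurations.
\end{theorem}

\begin{proof}
Let $W$ be the set of points in Lemma~\ref{Wpoints}. The configurations \eqref{chalco} have spectral measure supported on $W$, and finite energy. By \eqref{energy}, a state is then a ground state if and only if $\mu$ is supported on $W$.

In that case $\sigma$ is almost surely $4\Z^3$-periodic, by \eqref{spectral}. Its Fourier coefficient at $k$ has mean square $\mu(\{k\})$, and so vanishes almost surely for $k\notin W$. Since $(-1)^{z_{i+2}}=(-1)^{z_{i+1}}(-1)^{z_i}$ on $\Lambda$, we obtain
$$
\sigma_z=\sum_{i=1}^3(-1)^{z_{i+1}}\Bigl(A_i\cos\frac{\pi z_i}2+B_i\sin\frac{\pi z_i}2\Bigr)
$$
with real $A_i,B_i$. On each of the four classes of $\Lambda$ modulo $2\Z^3$, the three summands have constant moduli and their signs vary independently. The corresponding amplitudes are
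$$
(A_1,A_2,A_3),\qquad(B_1,B_2,A_3),\qquad(B_1,A_2,B_3),\qquad(A_1,B_2,B_3).
$$
Since $\sigma_z^2=1$, each triple has one entry of modulus $1$ and two zero entries. If, say, $|A_3|=1$, then $A_1=A_2=B_1=B_2=0$ and $|B_3|=1$. This is \eqref{chalco}.
\end{proof}

\section{Examples and further remarks}\label{sec:further}

\subsection{Examples of interactions}

\begin{example}[inverse powers and screening]
The potential $r^{-s}$ corresponds to $d\nu=\Gamma(s/2)^{-1}\alpha^{s/2-1}d\alpha$, for every $s>0$. The Yukawa potential $e^{-\lambda r}/r$ and the potential $r^{-1}-(r^2+b^2)^{-1/2}$, which describes screening by a metallic gate, correspond respectively to
$$
d\nu=(\pi\alpha)^{-1/2}e^{-\lambda^2/(4\alpha)}d\alpha,\qquad d\nu=(\pi\alpha)^{-1/2}(1-e^{-\alpha b^2})\,d\alpha .
$$
Theorems~\ref{main}, \ref{strain} and \ref{fcc} apply to all of them. In terms of the occupation numbers $(1+\sigma_x)/2$, the last statement of Theorem~\ref{main} says that, for summable $f$, the half-filled striped crystal is the ground state on an open interval of chemical potentials.
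\end{example}

\begin{example}[truncated potentials]\label{zigzag}
Let $k$ be such that $\theta_1=\pi$ and $\theta_2=\pi/2$, and consider on the triangular lattice the zigzag configuration $\sigma_z=\sqrt2\cos(k\cdot z+\pi/4)$. Its spectral measure is carried by $\pm k$, where $t=0$ and $g=\frac14$. If the interaction is cut after distance $2$, then by \eqref{shells} its energy exceeds that of the stripes by
$$
2f(\sqrt3)-4f(2).
$$
This is negative for $f(r)=r^{-1}$ and for $f(r)=r^{-3}$. In these cases the truncated model does not have striped ground states, while the full model does.
\end{example}

\subsection{A conjecture for general planar lattices}

Our results concern zero temperature only, and in the plane they do not cover lattices far from the triangular one. Every planar lattice is generated by vectors $a_1,a_2,a_3$ with zero sum and nonpositive scalar products, which we may label so that $a_3$ is the longest. The configuration $\chi_3$ is then the checkerboard in the basis $a_1,a_2$. It is optimal for rectangular lattices by \cite{BK}, and near the triangular lattice by Theorem~\ref{strain}. We have not proved the intermediate cases.

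\begin{conjecture}
On every planar lattice, and for every admissible potential, $\chi_3$ is a ground state.
\end{conjecture}

\end{document}
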